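\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}

\begin{document}
\title{Optimal creation of log-concavity by the Dirichlet heat flow\\ and the sharp boundary Harnack inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Dirichlet heat flow in a convex domain preserves log-concavity. We prove that it also creates log-concavity from every nonnegative initial datum, and we find the optimal waiting time. For convex domains of diameter $D$, in any dimension and with no regularity assumption:
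\begin{itemize}
\item[(1)] every nonnegative solution is log-concave for $t\ge T_*D^2$, where $T_*=0.041660\ldots<1/24$ comes from a zero of the Eisenstein series $E_2$; at any earlier time even quasi-concavity can fail;
\item[(2)] every $F$-concavity preserved by the flow, including hot-concavity, is created by the time $2D^2$;
\item[(3)] the cross-ratios of the Dirichlet heat kernel are bounded by those of the interval of length $D$.
\end{itemize}
Assertion (3) gives, at every time, the best constant in the global parabolic boundary Harnack inequality for convex domains. Its limit as $t\to\infty$ contains the fundamental gap theorem of Andrews and Clutterbuck.
\end{abstract}

\tableofcontents

\section{Introduction}
In what follows $\Omega\subset\R^n$, $n\ge1$, is open, convex and non-empty. By a \emph{datum} we mean a nonnegative $\phi\in L^\infty(\Omega)$ with $\phi\neq0$. The Dirichlet heat flow (DHF) assigns to $\phi$ the bounded solution $u=e^{t\Delta_\Omega}\phi$ of
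\begin{equation}\tag{H}
\partial_tu=\Delta u\ \text{ in }\Omega\times(0,\infty),\qquad u=0\ \text{ on }\partial\Omega\times(0,\infty),\qquad u(\cdot,0)=\phi .
\end{equation}
Brascamp and Lieb \cite{BL} proved that $u(\cdot,t)$ is log-concave if $\phi$ is.

Ishige, Salani and Takatsu \cite{IST} determined how far this theorem extends. Let $I=[0,a)$ with $a\in(0,\infty]$. A function $F:I\to[-\infty,\infty)$ is \emph{admissible} if it is strictly increasing, continuous in $(0,a)$, and $F(0)=-\infty$. A function $f:\Omega\to I$ is \emph{$F$-concave} if $F(f)$ is concave. Such a function is quasi-concave, that is, it has convex superlevel sets. One concavity is \emph{weaker} than another if it is implied by it. \emph{Hot-concavity} is $H_a$-concavity, where $H_\infty=\log$ and, for $a<\infty$, $H_a$ is the inverse of
\[
z\mapsto a(4\pi)^{-1/2}\int_{-\infty}^ze^{-r^2/4}\,dr .
\]
By \cite{IST}, hot-concavity is the strongest $F$-concavity preserved by DHF and, for $n\ge2$, log-concavity is the weakest. Below log-concavity the flow may destroy even the convexity of the superlevel sets (see also \cite{IS}).

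Preservation theorems need a concave datum. Yet in a bounded domain all positive solutions approach multiples of the ground state, so concavity should appear by itself. The following results are known.

\begin{proposition}\label{known}\
\begin{itemize}
\item[{\rm(1)}] If $\Omega=\R^n$ and $\phi$ has compact support, then $u(\cdot,t)$ is log-concave for large $t$.
\item[{\rm(2)}] The same conclusion holds for any datum if $\Omega$ is smooth, bounded and uniformly convex.
\end{itemize}
\end{proposition}
Both assertions are due to Lee and V\'azquez \cite{LV1,LV2}, and Ishige \cite{I} studied finer eventual concavity properties in $\R^n$. Assertion (1) rests on the formula for the Gauss kernel. Assertion (2) rests on smooth convergence up to the boundary, and the resulting time depends on the regularity and the curvature of $\partial\Omega$. This leaves three questions.
\begin{itemize}
\item[({\bf Q1})] Does DHF create log-concavity in every convex domain, and how long can this take?
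\item[({\bf Q2})] Are weaker concavities created sooner? Can stronger ones be created?
\item[({\bf Q3})] Is every concavity preserved by DHF also created by it?
\end{itemize}

\begin{definition}\label{defE}\
\begin{itemize}
\item[{\rm(i)}] For $\tau>0$, set
\[
E(\tau):=1-24\sum_{m=1}^\infty\frac{m}{e^{8m\tau}-1},\qquad
\Theta(\tau):=\left(\frac{\sum_{k\ge1}k^2e^{-k^2\tau}}{\sum_{k\ge1}(-1)^{k-1}k^2e^{-k^2\tau}}\right)^2 .
\]
Since $E$ increases strictly from $-\infty$ to $1$, there is a unique $T_*>0$ with $E(\pi^2T_*)=0$.
\item[{\rm(ii)}] Let $F$ be admissible on $I$. The \emph{creation time} $T_n(F)\in[0,\infty]$ is the infimum of all $T$ with the following property: $e^{t\Delta_\Omega}\phi$ is $F$-concave whenever $\Omega\subset\R^n$ is a bounded convex domain, $\phi$ is a datum with values in $I$, and $t\ge T(\diam\Omega)^2$.
\end{itemize}
\end{definition}
The function $E$ is the Eisenstein series $E_2$ in the variable $q=e^{-8\tau}$. Summing the series gives $T_*=0.041660\ldots$, just below $1/24$. Our first theorem answers the three questions.

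\begin{theorem}\label{main}
Let $n\ge1$, let $\phi$ be a datum, and let $u=e^{t\Delta_\Omega}\phi$.
\begin{itemize}
\item[{\rm({\bf A1})}] If $\diam\Omega\le D<\infty$, then
\begin{equation}\label{hess}
\nabla^2\log u\le-\frac{\pi^2}{D^2}\,E\Big(\frac{\pi^2t}{D^2}\Big)\,\Id\quad\text{in }\Omega\times(0,\infty),
\end{equation}
and the constant is optimal for all $n$, $D$ and $t$. In particular, $u(\cdot,t)$ is log-concave for $t\ge T_*D^2$ and has exactly one maximum point for $t>T_*D^2$.

If $\Omega$ is any convex domain and the support of $\phi$ has diameter $d<\infty$, then
\begin{equation}\label{hess2}
\nabla^2\log u\le\Big(-\frac1{2t}+\frac{d^2}{16t^2}\Big)\Id\quad\text{in }\Omega\times(0,\infty),
\end{equation}
so $u(\cdot,t)$ is log-concave for $t\ge d^2/8$.
\item[{\rm({\bf A2})}] For every $t<T_*D^2$, quasi-concavity fails at time $t$ for some datum in some convex domain of $\R^n$ of diameter $D$. Hence $T_n(F)=T_*$ for every $F$-concavity weaker than log-concavity. If $I=[0,\infty)$ and $n\ge2$, then $T_n(F)=\infty$ for every other $F$.
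\item[{\rm({\bf A3})}] $T_n(H_a)\le2$ for all $a\in(0,\infty]$. Hence $T_*\le T_n(F)\le2$ for every $F$-concavity preserved by DHF.
\end{itemize}
\end{theorem}
The constant $2$ in ({\bf A3}) is not claimed to be optimal. Inequality \eqref{hess} is an upper counterpart, for the Dirichlet problem, of Hamilton's lower bound $\nabla^2\log u\ge-\Id/(2t)$ \cite{H}. In the extremal situation, equal amounts of heat are released next to the two ends of a thin rod.

Our second theorem compares two different solutions and gives the exact speed at which DHF forgets its datum. Let $K_D(s,r,t)$ be the Dirichlet heat kernel of $(-D/2,D/2)$, so that $K_\infty$ is the Gauss kernel.

\begin{theorem}\label{harnack}
Let $\diam\Omega\le D\le\infty$, let $V:\Omega\to[0,\infty)$ be convex, and let $G$ be the Dirichlet heat kernel of $\Delta-V$ in $\Omega$.
\begin{itemize}
\item[{\rm(1)}] For $x,x',y,y'\in\Omega$ and $t>0$, with $s=|x-x'|/2$ and $\rho=|y-y'|/2$,
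\begin{equation}\label{cross}
\frac{G(x,y,t)\,G(x',y',t)}{G(x',y,t)\,G(x,y',t)}\le\left(\frac{K_D(s,\rho,t)}{K_D(-s,\rho,t)}\right)^2 .
\end{equation}
\item[{\rm(2)}] Let $D<\infty$, and let $u$, $\tilde u$ solve the Cauchy--Dirichlet problem for $\partial_t-\Delta+V$ with any two data. Then
\begin{equation}\label{bhi}
\sup_\Omega\frac{u(\cdot,t)}{\tilde u(\cdot,t)}\le\Theta\Big(\frac{\pi^2t}{D^2}\Big)\inf_\Omega\frac{u(\cdot,t)}{\tilde u(\cdot,t)}\qquad\text{for }t>0 .
\end{equation}
\end{itemize}
Both inequalities are optimal for all $n$, $D$ and $t$, already for $V=0$. Furthermore, \eqref{hess} and \eqref{hess2} remain true in the presence of $V$.
\end{theorem}
With unspecified constants, \eqref{bhi} is a classical consequence of the boundary Harnack principle \cite{FGS} or of intrinsic ultracontractivity \cite{DS}. Non-optimal dimension-free constants can be derived from Wang's Harnack inequality \cite{W}. We are not aware of an earlier determination of the best constant. Since $\Theta(\tau)-1\sim16e^{-3\tau}$ as $\tau\to\infty$, inequality \eqref{bhi} implies the fundamental gap theorem $\lambda_2-\lambda_1\ge3\pi^2/D^2$ of Andrews and Clutterbuck \cite{AC} (Corollary~\ref{gap}). Thus the interval is extremal pointwise and at every time, as well as in the asymptotic rate.

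Our method starts from \cite{AC}, where a modulus of log-concavity of \emph{one} solution is propagated by a two-point maximum principle (see also the survey \cite{A}). The case $u_1=u_2$ of Proposition~\ref{mp} below is a version of that principle. Moduli that change sign, of the hyperbolic tangent type met in Lemma~\ref{initial}, were used in $\R^n$ by Conforti \cite{Co} and by Chaintron, Conforti and Eichinger \cite{CCE}.

We add two ingredients. First, a single one-dimensional solution, with two point sources, supplies a modulus for \emph{all} data. Second, \eqref{cross} comes from a maximum principle for a \emph{pair} of solutions, which couples a mixed modulus of concavity with the modulus of continuity of their quotient. The first modulus controls the drift in the equation for the second. The second provides the boundary condition for the first on the diagonal.

Section~2 introduces the one-dimensional model and an approximation scheme. Section~3 contains the examples that prove optimality, and Section~4 the coupled maximum principle. In Section~5 we deduce Theorem~\ref{harnack}, ({\bf A1}) and ({\bf A2}). In Section~6 we compare the Hessians of $\log u$ and of the logarithm of the ground state, and prove ({\bf A3}).

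\section{Preliminaries}
We write $\Gamma_t$ for the Gauss kernel $(4\pi t)^{-n/2}e^{-|x|^2/4t}$, in any dimension. When $D<\infty$, parabolic scaling allows us to take $D=\pi$. In this case
\[
K_\pi(s,r,t)=\frac2\pi\sum_{k\ge1}e^{-k^2t}\sin\big(k(\tfrac\pi2-s)\big)\sin\big(k(\tfrac\pi2-r)\big).
\]
Moving the source to an endpoint, we obtain
\begin{equation}\label{b}
b(s,t):=\lim_{\rho\to\pi/2}\frac{\pi K_\pi(s,\rho,t)}{\pi-2\rho}=\sum_{k\ge1}ke^{-k^2t}\sin\big(k(\tfrac\pi2-s)\big).
\end{equation}
This function solves the heat equation. By Hopf's lemma it is positive for $|s|<\pi/2$, and $\partial_sb(-\pi/2,t)>0$. The last quantity is the denominator in the definition of $\Theta$.

\begin{lemma}\label{model}
Set $w_*(s,t):=b(s,t)+b(-s,t)$ and $L(t):=2\partial_sb(0,t)/b(0,t)$. Then
\begin{equation}\label{modelid}
\partial_s^2\log w_*(0,t)=-E(t),\qquad \lim_{s\to\pi/2}\Big(\frac{b(s,t)}{b(-s,t)}\Big)^2=\Theta(t).
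\end{equation}
For $t\ge2$ we have $\Theta(t)\le1+17e^{-3t}$ and $L(t)\le9e^{-3t}$.
\end{lemma}
{\bf Proof.} Since $w_*$ is an even solution of the heat equation, $\partial_s^2\log w_*(0,t)=\partial_t\log b(0,t)$. Jacobi's identity gives
\[
b(0,t)=\sum_{j\ge0}(-1)^j(2j+1)e^{-(2j+1)^2t}=e^{-t}\prod_{m\ge1}(1-e^{-8mt})^3,
\]
whose logarithmic derivative is $-E(t)$. The second identity in \eqref{modelid} follows from l'H\^opital's rule.

Let $t\ge2$ and $q=e^{-3t}\le e^{-6}$. Estimating the alternating series by their first terms, we get
\[
\Theta(t)\le\Big(\frac{1+4.01q}{1-4q}\Big)^2\le1+17q,\qquad L(t)\le\frac{8q}{1-3e^{-8t}}\le9q.\qquad\Box
\]

The following notion is the one that the flow will preserve.

\begin{definition}\label{control}
Let $\diam\Omega\le D\le\infty$. Let $f_1,f_2$ be positive in $\Omega$ and $w$ positive in $(-D/2,D/2)$. For $m\in\Omega$ and $e\in S^{n-1}$, set
\[
R(s):=\frac{f_1(m+se)\,f_2(m-se)}{w(s)^2}\qquad\text{for all $s\in\R$ with }m\pm se\in\Omega .
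\]
We say that \emph{$w$ controls $(f_1,f_2)$ in $\Omega$} if, for all $m$ and $e$,
\[
{\rm(C1)}\ \ R\text{ is nonincreasing for }s\ge0,\qquad\quad{\rm(C2)}\ \ R(s)\le R(-s)\text{ for }s\ge0 .
\]
\end{definition}
Control is unaffected by multiplying $f_1$, $f_2$ or $w$ by positive constants, and it passes to positive pointwise limits. If an even $w$ controls $(f,f)$, then $R$ has a maximum at $0$. For $C^2$ functions this gives
\begin{equation}\label{infinitesimal}
\nabla^2\log f\le(\log w)''(0)\,\Id\quad\text{in }\Omega .
\end{equation}

\begin{lemma}\label{initial}
Let $\varepsilon>0$ and $\rho\ge0$.
\begin{itemize}
\item[{\rm(1)}] If $|y-y'|\le2\rho$, then $\Gamma_\varepsilon(\cdot-\rho)$ controls $(\Gamma_\varepsilon(\cdot-y),\Gamma_\varepsilon(\cdot-y'))$ in $\R^n$.
\item[{\rm(2)}] Let $\mu\ne0$ be a finite positive measure whose support has diameter at most $2\rho$. Then $\Gamma_\varepsilon(\cdot-\rho)+\Gamma_\varepsilon(\cdot+\rho)$ controls $(\Gamma_\varepsilon*\mu,\Gamma_\varepsilon*\mu)$ in $\R^n$.
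\end{itemize}
\end{lemma}
{\bf Proof.} In case (1), $R(s)=R(0)\exp\big(s(\langle y-y',e\rangle-2\rho)/2\varepsilon\big)$ is nonincreasing on $\R$.

In case (2), $R$ is even, so only (C1) needs proof. Choose $c$ such that $\xi(y):=\langle y,e\rangle-c$ lies in $[-\rho,\rho]$ on the support of $\mu$. With $\theta=s/2\varepsilon$, we have
\[
R(s)=\text{const}\cdot\frac{\mathcal E(\theta)\mathcal E(-\theta)}{\cosh^2(\rho\theta)},\qquad
\mathcal E(\theta):=\int e^{\theta\xi(y)}\,\Gamma_\varepsilon(m-y)\,d\mu(y).
\]
Put $g=(\log\mathcal E)'$. We must show that $g(\theta)-g(-\theta)\le2\rho\tanh(\rho\theta)$ for $\theta\ge0$. This is clear if $\xi$ is constant $\mu$-almost everywhere.

Otherwise, $g$ and $g'$ are the mean and the variance of $\xi$ for a probability measure equivalent to $\mu$. Hence $|g|<\rho$ and $0\le g'\le\rho^2-g^2$. Thus $g=\rho\tanh\alpha$ with $0\le\alpha'\le\rho$. The claim follows because, for $p\ge q$,
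\[
\tanh p-\tanh q=\frac{2\sinh(p-q)}{\cosh(p+q)+\cosh(p-q)}\le2\tanh\frac{p-q}2.\qquad\Box
\]

To avoid any analysis at $\partial\Omega$, we replace the boundary condition by a potential. Call $W:\R^n\to[0,\infty)$ \emph{regular} if it is smooth and convex and each of its derivatives of order at least two is bounded.

\begin{lemma}\label{apriori}
Let $W$ be regular, $\varepsilon>0$, and $\mu\neq0$ a finite positive measure with compact support. Then $u=e^{t(\Delta-W)}(\Gamma_\varepsilon*\mu)$ is smooth and positive in $\R^n\times[0,\infty)$, and $\nabla^2\log u$ is bounded in $\R^n\times[0,T]$ for every $T>0$.
\end{lemma}
{\bf Proof.} Let $B$ be Brownian motion with generator $\Delta$. By the Feynman--Kac formula \cite{S}, $u(x,t)=\int P(x,y,t)\,d\mu(y)$, where
\[
P(x,y,t)=\mathbb E\Big[\Gamma_\varepsilon(x+B_t-y)\exp\Big(-\int_0^tW(x+B_r)\,dr\Big)\Big].
\]
Smoothness follows by differentiating under the expectation and using the equation.

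Marginals of log-concave functions are log-concave \cite{P,BL}. Applying this to Riemann sums for the time integral shows that $P$ is log-concave in $(x,y)$. For $t\le T$ and a suitable constant $C$, the random variable above, multiplied by $e^{C(|x|^2+|y|^2)/2}$, is log-convex in $(x,y)$. By H\"older's inequality the same holds for its expectation. Therefore
\[
-C\,\Id\le\nabla^2_{(x,y)}\log P\le0 .
\]
In particular $\nabla_x\log P$ is $C$-Lipschitz in $y$. Now $\nabla^2\log u$ is the mean of $\nabla_x^2\log P$ plus the covariance of $\nabla_x\log P$, both taken with respect to the probability measure $P\,d\mu/u$. Both terms are bounded. $\Box$

\begin{lemma}\label{approx}
Let $\Omega$, $D$, $V$ and $G$ be as in Theorem~{\rm\ref{harnack}}. There are regular potentials $W_j$ on $\R^n$ and even regular potentials $\overline W_j$ on $\R$ with the following properties. Each pair $(W,\overline W)=(W_j,\overline W_j)$ satisfies
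\begin{equation}\label{modulus}
\langle\nabla W(m+se)-\nabla W(m-se),e\rangle\ge2\overline W'(s)\qquad(m\in\R^n,\ s\ge0,\ |e|=1).
\end{equation}
The heat kernels of $\Delta-W_j$ and $\partial_s^2-\overline W_j$ converge pointwise to $G$ and $K_D$, for space variables in $\Omega$ and in $(-D/2,D/2)$ respectively.
\end{lemma}
{\bf Proof.} Set $V_j(x)=\inf_{y\in\Omega}(V(y)+j|x-y|)$. This function is nonnegative, convex and Lipschitz, and it equals $V$ on any given compact subset of $\Omega$ for large $j$. Let $W_j$ be the mollification of $V_j+j\operatorname{dist}(\cdot,\Omega)^2$ at scale $1/j$.

If $D=\infty$, put $\overline W_j=0$; then \eqref{modulus} is just convexity. Otherwise put $\overline W_j(s)=j\zeta(|s|-D/2)$, where $\zeta$ is regular, vanishes exactly on $(-\infty,0]$, and satisfies $\zeta''\le1$. The gradient of $\operatorname{dist}(\cdot,\Omega)^2$ is $2(x-\Pi x)$, where $\Pi$ is the projection onto $\overline\Omega$. Since $|\Pi x-\Pi x'|\le\min\{|x-x'|,D\}$, the left side of \eqref{modulus} is at least $4j(s-D/2)_+\ge2\overline W_j'(s)$.

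Let $x,y\in\Omega$, and let $\beta$ be the Brownian bridge from $x$ to $y$ in time $t$. The heat kernel of $\Delta-W_j$ is
\[
\Gamma_t(x-y)\,\mathbb E\exp\Big(-\int_0^tW_j(\beta_r)\,dr\Big).
\]
The exponential tends to $\exp(-\int_0^tV(\beta_r)\,dr)$ if $\beta$ stays in $\Omega$, and to $0$ if $\beta$ leaves $\overline\Omega$. Almost surely one of these cases occurs, because on hitting $\partial\Omega$ the path immediately crosses a supporting hyperplane. Dominated convergence gives the Feynman--Kac formula for $G$. The same argument applies to $\overline W_j$. $\Box$

\section{Obstructions to the creation of $F$-concavity}
\begin{proposition}\label{sharp}
Let $n\ge1$ and $D,t\in(0,\infty)$.
\begin{itemize}
\item[{\rm(1)}] Let $c>\pi^2D^{-2}E(\pi^2t/D^2)$. There are a box $\Omega\subset\R^n$ of diameter $D$ and a datum such that $u(\cdot,t)$ is even in $x_1$ and $\partial_{x_1}^2\log u(\cdot,t)>-c$ on $\{x_1=0\}$. If $t<T_*D^2$, they can be chosen so that $u(\cdot,t)$ is not quasi-concave.
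\item[{\rm(2)}] For $V=0$, the right side of \eqref{cross} and the constant in \eqref{bhi} cannot be decreased.
\end{itemize}
\end{proposition}
{\bf Proof.} We use boxes $\Omega=(-\ell/2,\ell/2)\times Q$ of diameter $D$, with $\ell$ as close to $D$ as we wish. Their heat kernel is the product of $K_\ell$ and the heat kernel of $Q$.

For (1), choose $\ell$ with $c>\pi^2\ell^{-2}E(\pi^2t/\ell^2)$, and rescale so that $\ell=\pi$. Let $\phi$ be the characteristic function of $\{|x_1|>\pi/2-\eta\}$. Then $u$ is the product of an even function $u_\eta(x_1,t)$ and a positive function independent of $x_1$. The series for $K_\pi$ shows that $\pi\eta^{-2}u_\eta(\cdot,t)\to w_*(\cdot,t)$ in $C^2$ as $\eta\to0$. The first claim now follows from \eqref{modelid}. If $t<T_*D^2$ we may take $c=0$. Then $u_\eta(\cdot,t)$ has a strict local minimum at $0$, which excludes quasi-concavity.

For (2), fix $z\in Q$ and take $x,x'=(\pm s,z)$ and $y,y'=(\pm\rho,z)$. The left side of \eqref{cross} equals $(K_\ell(s,\rho,t)/K_\ell(-s,\rho,t))^2$, and we let $\ell\to D$. If instead we first let $\rho\to\ell/2$ and then $s\to\ell/2$, this quantity tends to $\Theta(\pi^2t/\ell^2)$ by Lemma~\ref{model}. Data concentrating at $y$ and $y'$ then give the claim for \eqref{bhi}. $\Box$
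\medskip

For $D=\infty$, equality holds in \eqref{cross} when $\Omega=\R^n$, $V=0$, and $x-x'$ and $y-y'$ point in the same direction.

\begin{proposition}\label{stronger}
Let $n\ge2$ and let $F$ be admissible on $[0,\infty)$. If $T_n(F)<\infty$, then $F$-concavity is weaker than log-concavity.
\end{proposition}
{\bf Proof.} Let $\Omega$ be the product of a bounded circular sector of angle $\pi/k$ and a cube in $\R^{n-2}$. Along a bisector of the sector, its ground state is a Bessel function $g(r)=cr^k(1+o(1))$ as $r\to0$, with $c>0$.

At any given time, every positive multiple of the ground state is the value of a solution of (H). Hence $r\mapsto F(Ag(r))$ is concave for all $A>0$. Take $A=1/g(\eta)$ and $r=\eta\sigma$, and let $\eta\to0$. We find that $F(\sigma^k)$ is concave for $\sigma>0$. Now put $\sigma=1+z/k$ and let $k\to\infty$. Then $F(e^z)$ is concave on $\R$. It is also increasing, so every log-concave function is $F$-concave. $\Box$

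\section{Preservation of two-point estimates}
\subsection{A coupled maximum principle in $\R^n$}
\begin{proposition}\label{mp}
Let $W\in C^\infty(\R^n)$ and an even $\overline W\in C^\infty(\R)$ satisfy \eqref{modulus}. Let $u_1,u_2,w$ be smooth positive solutions of
\[
\partial_tu_i=\Delta u_i-Wu_i\ \text{ in }\R^n\times[0,T],\qquad\partial_tw=w''-\overline Ww\ \text{ in }\R\times[0,T],
\]
with $\nabla^2\log u_i$ and $(\log w)''$ bounded. Suppose that, at $t=0$, the quotient $w(s)/w(-s)$ is nondecreasing and $w$ controls $(u_1,u_2)$ in $\R^n$. Then both properties hold for all $t\in[0,T]$.
\end{proposition}
{\bf Proof.} We omit $t$ from the notation, and primes on $w$, $\psi$, $\omega$, $\beta$ denote derivatives in $s$. Set
\[
X_i=-\nabla\log u_i,\quad\delta=\log\frac{u_1}{u_2},\quad\psi=-\frac{w'}w,\quad\omega(s)=\log\frac{w(s)}{w(-s)} .
\]
Then $\nabla\delta=X_2-X_1$ and $\omega'(s)=-\psi(s)-\psi(-s)$. The functions $X_i$ and $\psi$ are uniformly Lipschitz in space, and so grow at most linearly. With $S=X_1+X_2$ and $\beta=2\psi+\omega'=\psi(s)-\psi(-s)$, the equations become
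\begin{align}
\partial_tX_i&=\Delta X_i-2(X_i\cdot\nabla)X_i+\nabla W,&\partial_t\psi&=\psi''-2\psi\psi'+\overline W',\label{eqX}\\
\partial_t\delta&=\Delta\delta-S\cdot\nabla\delta,&\partial_t\omega&=\omega''-\beta\omega'.\label{eqd}
\end{align}

\noindent{\bf Step 1}: \emph{Monotonicity of $\omega$.} The function $g=\omega'$ grows at most linearly, is nonnegative at $t=0$, and solves $\partial_tg=g''-\beta g'-\beta'g$. Here $\beta'$ is bounded and $\beta(0)=0$. The maximum principle, with barrier $\varepsilon e^{Ct}(1+s^2)$, gives $\omega'\ge0$ on $\R\times[0,T]$.
\medskip

\noindent{\bf Step 2}: \emph{The system.} For $(m,s,e)\in\mathcal M:=\R^n\times[0,\infty)\times S^{n-1}$, put $x=m+se$ and $x'=m-se$. For $s>0$ these are coordinates on the set of pairs $x\ne x'$. With $R$ as in Definition~\ref{control}, define
\begin{align*}
Z&:=-\partial_s\log R=\langle X_1(x)-X_2(x'),e\rangle-2\psi(s),\\
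Y&:=\log R(-s)-\log R(s)=2\omega(s)-\delta(x)+\delta(x').
\end{align*}
We have $Z,Y\ge0$ at $t=0$, and we must prove the same for $t\le T$. By definition,
\begin{equation}\label{bc}
Y=0\quad\text{and}\quad\partial_sY=2Z\qquad\text{on }\{s=0\}.
\end{equation}

At a point with $s>0$, complete $e$ to an orthonormal basis $e_1,\dots,e_{n-1},e$, and set
\[
\cL f:=\frac{d^2}{dr^2}\Big|_{r=0}\Big(f(x+re,x'-re)+\sum_{i=1}^{n-1}f(x+re_i,x'+re_i)\Big).
\]
The operator $\cL$ is nonnegative at a local minimum. It acts as $\Delta$ on functions of $x$ alone or of $x'$ alone, and as $\partial_s^2$ on functions of $s$. The vector $e$ is constant along the lines used to define it.

Let $\cD_1:=2X_1(x)\cdot\nabla_x+2X_2(x')\cdot\nabla_{x'}$, and let $\eta$ be the component of $X_1(x)-X_2(x')$ orthogonal to $e$. Then $\cD_1s=Z+2\psi$ and $\cD_1e=\eta/s$. From \eqref{eqX} we get
\begin{align*}
(\partial_t-\cL+\cD_1)\langle X_1(x)-X_2(x'),e\rangle&=\langle\nabla W(x)-\nabla W(x'),e\rangle+|\eta|^2/s,\\
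(\partial_t-\cL+\cD_1)(2\psi)&=2\overline W'+2\psi'Z .
\end{align*}
Subtracting and using \eqref{modulus}, we obtain
\begin{equation}\label{Z}
(\partial_t-\cL+\cD_1+2\psi')Z\ge0\qquad\text{for }s>0 .
\end{equation}

Next, let $\cD:=S(x)\cdot\nabla_x+S(x')\cdot\nabla_{x'}$. We have $S(x)=2X_1(x)+\nabla\delta(x)$ and $S(x')=2X_2(x')-\nabla\delta(x')$. Also $\partial_sY=2\omega'-\langle\nabla\delta(x)+\nabla\delta(x'),e\rangle$. Hence
\[
\cD s=\tfrac12\langle S(x)-S(x'),e\rangle=Z+2\psi+\tfrac12\langle\nabla\delta(x)+\nabla\delta(x'),e\rangle=Z+\beta-\tfrac12\partial_sY .
\]
By \eqref{eqd}, $(\partial_t-\cL+\cD)Y=2\omega'(\cD s-\beta)$. Setting $\cD_2:=\cD+\omega'\partial_s$, we conclude that
\begin{equation}\label{Y}
(\partial_t-\cL+\cD_2)Y=2\omega'Z\qquad\text{for }s>0 .
\end{equation}

\noindent{\bf Step 3}: \emph{Barriers.} Let $\Lambda=1+|m|^2+s^2=1+(|x|^2+|x'|^2)/2$. The Lipschitz bounds and Step 1 give
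\begin{equation}\label{growth}
|Z|\le C\sqrt\Lambda,\qquad|Y|\le Cs\sqrt\Lambda,\qquad|\cD_i\Lambda|\le C\Lambda,\qquad\cD_2s\ge-Cs .
\end{equation}
For constants $N,\kappa>0$ to be chosen, set
\[
\chi(s)=s+\frac{1-e^{-Ns}}N,\qquad A=2e^{\kappa t}\Lambda,\qquad B=e^{\kappa t}\chi(s)\Lambda .
\]
We have $\chi\ge s$ and $0\le s\chi'\le\chi$. Furthermore $\cL\Lambda=2n$ and $\cL(\chi\Lambda)=\chi''\Lambda+4s\chi'+2n\chi$. So there is $C_0$, independent of $N$ and $\kappa$, such that $4\omega'\le C_0(1+s)$ and
\begin{align*}
(\partial_t-\cL+\cD_1+2\psi')A&\ge(\kappa-C_0)A,\\
(\partial_t-\cL+\cD_2)B&\ge e^{\kappa t}\Lambda\big(Ne^{-Ns}+(\kappa-C_0)\chi\big).
\end{align*}
Take $N=C_0+1$ and $\kappa=N^2+2C_0$. Since $Ne^{-Ns}\ge N-N^2s$, the last bracket exceeds $C_0(1+s)$. Therefore
\begin{equation}\label{barrier}
(\partial_t-\cL+\cD_1+2\psi')A>0,\qquad(\partial_t-\cL+\cD_2)B>2\omega'A .
\end{equation}
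On $\{s=0\}$ we have $B=0$ and $\partial_sB=A$.
\medskip

\noindent{\bf Step 4}: \emph{Conclusion.} Fix $\varepsilon>0$. By \eqref{growth}, we have $Z+\varepsilon A>0$ and $Y+\varepsilon B\ge0$ outside a compact subset of $\mathcal M\times[0,T]$. The same inequalities hold at $t=0$. Suppose that $Z+\varepsilon A$ vanishes somewhere, and let $t_1>0$ be the first time at which it does.

For $t\le t_1$ and $s>0$, it follows from \eqref{Y}, \eqref{barrier} and $\omega'\ge0$ that
\[
(\partial_t-\cL+\cD_2)(Y+\varepsilon B)>2\omega'(Z+\varepsilon A)\ge0 .
\]
A negative minimum of $Y+\varepsilon B$ on $\mathcal M\times[0,t_1]$ would be attained where $s>0$ and $t>0$, which this inequality forbids. Thus $Y+\varepsilon B\ge0$ up to time $t_1$.

This function vanishes on $\{s=0\}$, so its $s$-derivative is nonnegative there. By \eqref{bc}, $2Z+\varepsilon A\ge0$ on $\{s=0\}$, and hence $Z+\varepsilon A>0$ on $\{s=0\}$. The zero of $Z+\varepsilon A$ at time $t_1$ therefore has $s>0$. At that point
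\[
(\partial_t-\cL+\cD_1+2\psi')(Z+\varepsilon A)\le0,
\]
which contradicts \eqref{Z} and \eqref{barrier}.

So $Z+\varepsilon A>0$ on $\mathcal M\times[0,T]$. The argument for $Y$ then gives $Y+\varepsilon B\ge0$ on the same set. Letting $\varepsilon\to0$ finishes the proof. $\Box$

\subsection{Passage to convex domains}
Let $\Omega$, $D$, $V$ and $G$ be as in Theorem~\ref{harnack}. For a finite positive measure $\mu\ne0$ on $\Omega$, write
\[
u_\mu(x,t):=\int_\Omega G(x,y,t)\,d\mu(y).
\]

\begin{proposition}\label{dom}
Let $0\le\rho<D/2$ and $t>0$.
\begin{itemize}
\item[{\rm(1)}] If $y,y'\in\Omega$ and $|y-y'|\le2\rho$, then $K_D(\cdot,\rho,t)$ controls $(G(\cdot,y,t),G(\cdot,y',t))$ in $\Omega$. Moreover, $K_D(s,\rho,t)/K_D(-s,\rho,t)$ is nondecreasing in $s$.
\item[{\rm(2)}] If the support of $\mu$ has diameter at most $2\rho$, then $K_D(\cdot,\rho,t)+K_D(\cdot,-\rho,t)$ controls $(u_\mu(\cdot,t),u_\mu(\cdot,t))$ in $\Omega$.
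\end{itemize}
\end{proposition}
{\bf Proof.} Take the potentials $W_j,\overline W_j$ of Lemma~\ref{approx} and the initial functions of Lemma~\ref{initial}. The initial quotient $w(s)/w(-s)$ equals $e^{s\rho/\varepsilon}$ in case (1) and $1$ in case (2). By Lemma~\ref{apriori}, used in dimensions $n$ and $1$, the corresponding solutions satisfy all the hypotheses of Proposition~\ref{mp}.

Let first $\varepsilon\to0$ and then $j\to\infty$. The heat kernels involved are continuous and bounded by the Gauss kernel. Hence, by Lemma~\ref{approx} and dominated convergence, the solutions converge pointwise to the positive functions in the statement. Control and monotonicity pass to the limit. $\Box$

\section{Main theorems}
{\bf Proof of Theorem~\ref{harnack}.} Inequality \eqref{cross} is condition (C2) in Proposition~\ref{dom}~(1), with $\rho=|y-y'|/2$.

Now let $D=\pi$. Letting $\rho\to\pi/2$ in the same proposition and using \eqref{b}, we see that $b(\cdot,t)$ controls $(G(\cdot,y,t),G(\cdot,y',t))$ for \emph{all} $y,y'\in\Omega$. We also see that $b(s,t)/b(-s,t)$ is nondecreasing. Condition (C2) is bilinear in $(f_1,f_2)$, so we may integrate it against $d\mu(y)\,d\nu(y')$. Together with \eqref{modelid}, this gives
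\begin{equation}\label{ratio}
\frac{u_\mu(x,t)\,u_\nu(x',t)}{u_\mu(x',t)\,u_\nu(x,t)}\le\Big(\frac{b(s,t)}{b(-s,t)}\Big)^2\le\Theta(t),\qquad s=\frac{|x-x'|}2 .
\end{equation}
This proves \eqref{bhi}. Optimality was shown in Section~3. For later use we take logarithms in \eqref{ratio} and let $s\to0$, which gives
\begin{equation}\label{lip}
|\nabla\log u_\mu-\nabla\log u_\nu|\le L(t).
\end{equation}

We turn to \eqref{hess}, still with $D=\pi$. Let $\mu$ be the restriction of $\phi\,dy$ to a large compact subset of $\Omega$. Such a subset has diameter less than $\pi$. Letting $\rho\to\pi/2$ in Proposition~\ref{dom}~(2), we find that $w_*(\cdot,t)$ controls $(u_\mu,u_\mu)$. Exhausting $\Omega$, we deduce that it controls $(u,u)$. Since $V$ is locally Lipschitz, $u(\cdot,t)\in C^2(\Omega)$. Thus \eqref{infinitesimal} and \eqref{modelid} yield \eqref{hess}.

For \eqref{hess2}, use Proposition~\ref{dom}~(2) with $D=\infty$ and $\rho=d/2$. The controlling function is a multiple of $e^{-s^2/4t}\cosh(sd/4t)$, and \eqref{infinitesimal} applies again. $\Box$
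\medskip

\noindent{\bf Proof of ({\bf A1}) and ({\bf A2}).} Inequalities \eqref{hess} and \eqref{hess2} have just been proved. For $t>T_*D^2$ the function $u(\cdot,t)$ is strictly log-concave and vanishes on $\partial\Omega$, so it has exactly one maximum point.

Proposition~\ref{sharp}~(1) gives the optimality of \eqref{hess} and the failure of quasi-concavity. Multiplying its datum by a small constant, we get $T_n(F)\ge T_*$ for every admissible $F$. Equality holds by ({\bf A1}) if $F$-concavity is weaker than log-concavity. The last assertion of ({\bf A2}) is Proposition~\ref{stronger}. $\Box$

\begin{corollary}\label{gap}
Let $\diam\Omega\le D<\infty$ and let $V\ge0$ be bounded and convex. Let $\lambda_1<\lambda_2\le\cdots$ be the Dirichlet eigenvalues of $-\Delta+V$, and $\Phi>0$ the ground state with $\|\Phi\|_{L^2}=1$. Then, with $\Theta=\Theta(\pi^2t/D^2)$,
\[
\Theta^{-1}\le\frac{e^{\lambda_1t}G(x,y,t)}{\Phi(x)\Phi(y)}\le\Theta,\qquad\sum_{k\ge1}e^{-(\lambda_k-\lambda_1)t}\le\Theta .
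\]
In particular, $\lambda_2-\lambda_1\ge3\pi^2/D^2$.
\end{corollary}
{\bf Proof.} As a function of $x$, the middle quotient has mean $1$ with respect to $\Phi^2dx$. By \eqref{ratio}, with $\mu$ the Dirac mass at $y$ and $d\nu=\Phi\,dx$, its supremum is at most $\Theta$ times its infimum. This gives the first claim. Put $y=x$ and integrate against $\Phi^2dx$ to get the second. Finally let $t\to\infty$ and use Lemma~\ref{model}. $\Box$

\section{Further study of the creation of $F$-concavity}
In this section $V=0$ and $\diam\Omega\le D<\infty$. Let $\lambda$ be the first Dirichlet eigenvalue, $\Phi$ the ground state normalized by $\max\Phi=1$, and $M:=-\nabla^2\log\Phi$. When $D=\pi$ we have
\begin{equation}\label{M}
\lambda\ge1,\qquad M\ge\Id .
\end{equation}
The first inequality holds because $\Omega$ lies in a slab of width $\pi$. The second is due to \cite{AC}, and also follows from \eqref{hess} with $\phi=\Phi$ and $t\to\infty$.

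\subsection{Convergence of the Hessian}
The matrix $M$ is unbounded near $\partial\Omega$, and $\partial\Omega$ may have corners. Even so, the convergence of $-\nabla^2\log u$ to $M$ is uniform in the relative sense.

\begin{theorem}\label{C2}
Let $\phi$ be any datum, $t\ge D^2/2$, and $\varepsilon=10^4e^{-3\pi^2t/D^2}$. Then
\[
(1-\varepsilon)M\le-\nabla^2\log e^{t\Delta_\Omega}\phi\le(1+\varepsilon)M\quad\text{in }\Omega .
\]
\end{theorem}
{\bf Proof.} Take $D=\pi$, so that $t\ge4$. Set
\[
f(x,t)=\frac{e^{\lambda t}u(x,t)}{\Phi(x)},\qquad q(x,y)=\frac{e^{2\lambda}G(x,y,2)\Phi(y)}{\Phi(x)} .
\]
Then $\int q\,dy=1$ and $f(x,t)=\int q(x,y)f(y,t-2)\,dy$. Interior estimates allow us to differentiate these identities in $x$.

By \eqref{lip}, $|\nabla_x\log q|\le L(2)$. Since $G$ is log-concave in $x$ \cite{BL}, we also have $\nabla_x^2\log q\le M$. Hence, with $M_1=M+L(2)^2\,\Id$, the matrix
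\[
Q(x,y):=q(x,y)M_1(x)-\nabla_x^2q(x,y)
\]
is nonnegative. It satisfies
\[
\int_\Omega Q\,dy=M_1,\qquad\int_\Omega Q\,f(y,t-2)\,dy=f(\cdot,t)M_1-\nabla^2f(\cdot,t).
\]
Let $f_-$ and $f_+$ be the infimum and the supremum of $f(\cdot,t-2)$. The last integral lies between $f_-M_1$ and $f_+M_1$, and $f_-\le f(\cdot,t)\le f_+$. By \eqref{bhi}, therefore,
\[
\pm\frac{\nabla^2f}{f}\le\frac{f_+-f_-}{f_-}M_1\le(\Theta(t-2)-1)M_1\quad\text{at time }t .
\]
Also $|\nabla\log f|\le L(t)$ by \eqref{lip}. Using \eqref{M} and Lemma~\ref{model}, we obtain
\[
\pm\nabla^2\log f\le\big(17e^{6-3t}(1+81e^{-12})+81e^{-6t}\big)M\le\varepsilon M .
\]
Since $-\nabla^2\log u=M-\nabla^2\log f$, the theorem follows. $\Box$

\subsection{Creation of hot-concavity}
We need a concavity property of $\Phi$ with some room to spare. Crasta and Fragal\`a \cite{CF} used the estimate of \cite{AC} to show that $(C-\log\Phi)^{1/2}$ is convex for large $C$. Qin, Sun and Wang \cite{QSW} treated the smaller positive exponents. The next lemma follows their idea, in the framework of the concavity maximum principle of Korevaar \cite{Ko} and Kennington \cite{Ke}.

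\begin{lemma}\label{loglog}
Let $D=\pi$ and $v=16\lambda-\log\Phi$. Then $\log v$ is convex in $\Omega$, that is, $\nabla v\otimes\nabla v\le vM$.
\end{lemma}
{\bf Proof.} Eigenvalues and ground states converge under approximation of $\Omega$ from inside by convex domains. So we may assume that $\Omega$ is smooth and uniformly convex. Put $z=\log v$. Since $v\ge2$,
\[
v\nabla^2z\ge-\frac{\nabla^2\Phi}\Phi+\frac{\nabla\Phi\otimes\nabla\Phi}{2\Phi^2}.
\]
The right side is positive definite near $\partial\Omega$. Indeed, on $\partial\Omega$ the gradient $\nabla\Phi$ is a nonzero normal vector, and $-\nabla^2\Phi$ is positive definite on tangent vectors.

Suppose that $z$ is not convex. Then
\[
\mathcal C(x_0,x_1):=z(\bar x)-\tfrac12\big(z(x_0)+z(x_1)\big),\qquad\bar x:=\tfrac12(x_0+x_1),
\]
is positive somewhere. It is nonpositive when $x_0$ and $x_1$ are close to a common boundary point. It tends to $-\infty$ at all other boundary points of $\Omega\times\Omega$. So it has a positive interior maximum at some $(x_0,x_1)$ with $x_0\ne x_1$.

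At this maximum $\nabla z$ takes a common value $\theta$ at $x_0$, $x_1$ and $\bar x$. Since $\Delta v=|\nabla v|^2+\lambda$, at these three points we have
\[
\Delta z=g(z),\qquad g(z):=(e^z-1)|\theta|^2+\lambda e^{-z}>0 .
\]
Put $\sigma_i=1/g(z(x_i))$ and $\bar\sigma=(\sigma_0+\sigma_1)/2$. The Laplacian of $\xi\mapsto\mathcal C(x_0+\sigma_0\xi,x_1+\sigma_1\xi)$ at $\xi=0$ equals $\bar\sigma^2g(z(\bar x))-\bar\sigma$, and it is nonpositive. Thus
\begin{equation}\label{harm}
\frac1{g(z(\bar x))}\ge\frac12\Big(\frac1{g(z(x_0))}+\frac1{g(z(x_1))}\Big).
\end{equation}

Let $v_i=v(x_i)$, labelled so that $v_0\le v_1$, and let $h=x_1-x_0$. Since $\nabla v(x_i)=v_i\theta$, it follows from \eqref{M} that
\[
|h|^2\le(v_1-v_0)\langle\theta,h\rangle,\qquad v_1-v_0\le v_1\langle\theta,h\rangle .
\]
Hence $v_1|\theta|^2\ge1$ and $v_0\ge v_1(1-\pi|\theta|)$. If $\pi|\theta|\le1/2$, then $v_0^2|\theta|^2\ge v_0/2\ge8\lambda$. Otherwise $v_0^2|\theta|^2\ge64\lambda^2/\pi^2\ge6\lambda$.

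In both cases $r:=\lambda e^{-2z}|\theta|^{-2}\le1/6$ for all $z\ge z(x_0)$. For such $z$,
\[
g'=e^z|\theta|^2(1-r)>0,\qquad g\le g''=e^z|\theta|^2(1+r),
\]
and so $gg''\le2(g')^2$. Thus $1/g$ is convex and strictly decreasing on $[z(x_0),\infty)$. Since $\mathcal C(x_0,x_1)>0$, this contradicts \eqref{harm}. $\Box$
\medskip

\noindent{\bf Proof of ({\bf A3}).} The case $a=\infty$ is contained in ({\bf A1}). For $a<\infty$ we may assume $a=1$ and $D=\pi$, so that $0\le\phi\le1$ and $t\ge2\pi^2>19$. Let $f$ be as in the proof of Theorem~\ref{C2}, let $v$ be as in Lemma~\ref{loglog}, and set $U=-\log u(\cdot,t)$.
\medskip

\noindent{\bf Step 1}: At the maximum point of $\Phi$ we have $f(\cdot,2)\le e^{2\lambda}$. By \eqref{bhi}, $f(\cdot,2)\le\Theta(2)e^{2\lambda}\le e^{3\lambda}$ in $\Omega$. The comparison principle extends this bound to later times. Therefore
\[
U\ge(t-3)\lambda-\log\Phi\ge v\ge16 .
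\]
By Lemma~\ref{loglog}, \eqref{lip} and \eqref{M}, every $\xi\in\R^n$ satisfies
\[
|\langle\nabla U,\xi\rangle|\le|\langle\nabla v,\xi\rangle|+L(t)|\xi|\le\big(\sqrt v+L(t)\big)\langle M\xi,\xi\rangle^{1/2}.
\]
Theorem~\ref{C2} gives $(1-\varepsilon)M\le\nabla^2U$. Both $\varepsilon$ and $L(t)$ are less than $10^{-3}$, so
\begin{equation}\label{U}
\nabla U\otimes\nabla U\le\tfrac32\,U\,\nabla^2U .
\end{equation}

\noindent{\bf Step 2}: Let
\[
\gamma(r):=-\log\Big((2\pi)^{-1/2}\int_r^\infty e^{-\sigma^2/2}\,d\sigma\Big).
\]
Then $U=\gamma(r)$ with $r=-H_1(u)/\sqrt2$, and we must show that $r$ is convex in $x$. The function $e^{r^2/2-\gamma(r)}$ is a Laplace transform of a positive function, so $\gamma''\le1$. Moreover $\gamma'>r$ and $\gamma=r^2/2+\log(\sqrt{2\pi}\,\gamma')$.

Since $U\ge16$, we have $r>0$, and hence
\[
16\le U\le\tfrac12(\gamma')^2+\log(\sqrt{2\pi}\,\gamma').
\]
This forces $\gamma'\ge4$. In that range $\log(\sqrt{2\pi}\,\gamma')\le(\gamma')^2/6$, so $(\gamma')^2\ge3U/2$. By \eqref{U},
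\[
\gamma'\,\nabla^2r=\nabla^2U-\frac{\gamma''}{(\gamma')^2}\nabla U\otimes\nabla U\ge\nabla^2U-\frac2{3U}\nabla U\otimes\nabla U\ge0 .
\]
Thus $u(\cdot,t)$ is $H_1$-concave, and $T_n(H_a)\le2$.

Finally, by \cite[Theorem~5.1]{IST}, every $F$-concavity on $[0,a)$ that is preserved by DHF is weaker than $H_a$-concavity. For such $F$ we get $T_n(F)\le2$, while $T_n(F)\ge T_*$ was shown in Section~5. This completes the proof of Theorem~\ref{main}. $\Box$

\end{document}
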